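\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,paralist,url}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{An exponential bound for the number of\\ hyperbolic reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $d\ge4$, the number of hyperbolic $d$-manifolds of volume at most $V$ grows like $V^{\Theta(V)}$. For reflection groups, Allcock proved an exponential lower bound in most dimensions up to $19$. We prove the matching upper bound: for every $d\ge4$, the number of Coxeter polytopes in $\HH^d$ of volume at most $V$ is at most exponential in $V$. The proof carries the Cheeger-type counting method of Adiprasito and Benedetti from triangulations to lattices.

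\noindent The method also shows:

(1) There are $2^{\Theta(n)}$ hyperbolic Coxeter polytopes of dimension at least four with at most $n$ facets.

(2) The number of quasi-reflective lattices is at most exponential in the covolume.
\end{abstract}

\section{Introduction}

By a theorem of Wang~\cite{Wang}, the isometry group of $\HH^d$, $d\ge4$, has only finitely many conjugacy classes of lattices of covolume at most $V$. How fast does their number grow? For torsion-free lattices, Burger, Gelander, Lubotzky and Mozes~\cite{BGLM} showed that it lies between $V^{aV}$ and $V^{bV}$, for positive constants $a$ and $b$. The growth is still superexponential if one counts commensurability classes~\cite{GL}.

The most classical lattices are those generated by reflections. They correspond to \emph{Coxeter polytopes}, the polytopes of finite volume whose dihedral angles are submultiples of $\pi$; see \cite{Vinberg,Belolipetsky} for surveys. These do not exist in dimensions above $995$~\cite{Khovanskii,Prokhorov}, and no classification is known in any dimension $d\ge4$ in which infinitely many have been found. Allcock~\cite{Allcock} proved that their number grows \emph{at least} exponentially with the volume for $d\le19$, $d\ne16,17$, and that the same holds for compact ones if $d\le6$. The arithmetic ones fall into finitely many commensurability classes~\cite{ABSW,Nikulin}. This is not so in general, already for compact polytopes in dimensions $4$ and $5$~\cite{BDR}.

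These results leave the growth type undecided. It could be exponential, as in Allcock's families, or superexponential, as for manifolds. To our knowledge, no exponential upper bound was available in any of Allcock's dimensions $d\ge4$. We show that the first alternative holds.

\begin{mainthm}[Theorem~\ref{thm:volume}]\label{main:volume}
For every $d\ge4$ there is a constant $C$ such that $\HH^d$ contains at most $C^V$ Coxeter polytopes of volume at most $V$, up to isometry.
\end{mainthm}

Hence the number of reflection groups of covolume at most $V$ is $2^{\Theta(V)}$ for $4\le d\le19$, $d\ne16,17$. The number of cocompact ones is $2^{\Theta(V)}$ for $4\le d\le6$. The assumption $d\ge4$ is necessary, since in dimensions $2$ and $3$ there are infinitely many Coxeter polytopes of bounded volume.

The idea comes from a different counting problem. Adiprasito and Benedetti~\cite{AB} turned Cheeger's finiteness theorem into an exponential bound for geometric triangulations of space forms. In their argument, bounds on the geometry supply convex pieces, and convexity lets a triangulation be encoded with boundedly many bits per simplex. We treat Wang's finiteness theorem in the same way. We show that every facet of a Coxeter polytope accounts for a definite amount of volume, and that small dihedral angles account for much more. It follows that the barycentric subdivision of the boundary is a geometric triangulation with $O(V)$ simplices, and that the angles take $O(V)$ bits to record. By Mostow--Prasad rigidity, these data determine the polytope.

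Classification efforts usually proceed by the number $n$ of facets, cf.~\cite{FT}. For fixed $d\ge4$ there are $n^{\Theta(n)}$ combinatorial types of simple $d$-polytopes with $n$ facets~\cite{Shemer,Alon}. We will see that only exponentially many of them have a hyperbolic realization without obtuse angles, and we obtain

\begin{mainthm}[Corollary~\ref{cor:facets}]\label{main:facets}
The total number of hyperbolic Coxeter polytopes of dimension at least four with at most $n$ facets is $2^{\Theta(n)}$.
\end{mainthm}

Finally, we consider \emph{quasi-reflective} lattices, cf.~\cite{BM}. Their mirrors bound a chamber with infinitely many facets, arranged periodically around a cusp. The best known example is Conway's group in dimension $25$~\cite{Conway}. Here we apply the Adiprasito--Benedetti bound to a flat torus in place of a sphere.

\begin{mainthm}[Theorem~\ref{thm:quasi}]\label{main:quasi}
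For every $d\ge4$, the number of conjugacy classes of quasi-reflective lattices in $\mathrm{Isom}(\HH^d)$ of covolume at most $V$ is at most exponential in $V$.
\end{mainthm}

We do not determine the base of the exponential. Nor do we give new lower bounds in the dimensions not covered by Allcock.

\section*{Preliminaries}

Throughout, $d\ge3$. We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ that depends only on $d$.

Let $\R^{d,1}$ be $\R^{d+1}$ with the form $\ip xy=-x_0y_0+x_1y_1+\dots+x_dy_d$. Let $\HH^d$ be the set of vectors with $\ip xx=-1$ and $x_0>0$. A \emph{polyhedron} is a set
\[
P=\{x\in\HH^d:\ \ip x{e_i}\le0\ \text{ for all } i\}
\]
with nonempty interior, where $\ip{e_i}{e_i}=1$, the hyperplanes $H_i=e_i^\perp\cap\HH^d$ form a locally finite family, and no inequality is redundant. Its \emph{facets} are the sets $F_i=P\cap H_i$, and its \emph{ridges} are the faces of codimension two. We put
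\[
g_{ij}=\ip{e_i}{e_j},\qquad s_i(x)=-\ip x{e_i}.
\]
For $x\in P$, the number $s_i(x)$ is the hyperbolic sine of the distance from $x$ to $H_i$.

We will work with two kinds of polyhedra, each equipped with a group $L$.
\begin{compactitem}[$\bullet$]
\item A \emph{polytope} has finitely many facets and finite volume. Its closure in the Klein model is a euclidean polytope, which defines its combinatorial type. Here $L$ is trivial.
\item A \emph{periodic polyhedron} is the region above a family of hemispheres in the upper half-space model. We require that the family consists of finitely many orbits under a lattice $L$ of horizontal translations of rank $d-1$, and that the closed base discs cover $\R^{d-1}$. The vertical projections of the facets form the power diagram of these discs. This is an $L$-periodic face-to-face tiling of $\R^{d-1}$ by convex polytopes.
\end{compactitem}
In both cases every facet is the convex hull of finitely many ordinary or ideal points. We count these points as vertices, but we do not count the point $\infty$ of a periodic polyhedron. A \emph{flag} is a chain of faces of dimensions $0,1,\dots,d-1$. The group $L$ acts freely on the faces. We write $n(P)$ and $\varphi(P)$ for the numbers of $L$-orbits of facets and of flags, and $\vol(P)$ for the volume of $P/L$.

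A polyhedron is \emph{acute-angled} if no dihedral angle exceeds $\pi/2$. It is a \emph{Coxeter polyhedron} if the angle at each ridge $F$ is $\pi/m_F$ for an integer $m_F\ge2$. The following facts are standard; see \cite{Vinberg,Geometry2} for the first two and \cite{Mostow,Prasad} for the third.
\begin{compactenum}[\rm (F1)]
\item Let $P$ be an acute-angled polytope or a Coxeter polyhedron, and let $i\ne j$. If $F_i$ and $F_j$ share a ridge with angle $\alpha$, then $g_{ij}=-\cos\alpha$. Otherwise $g_{ij}\le-1$. In particular, $g_{ij}\le0$.
\item The reflections $r_i$ in the facets of a Coxeter polyhedron $P$ generate a discrete group $W$ with fundamental domain $P$. Its defining relations are $r_i^2=1$, and $(r_ir_j)^{m_F}=1$ for each ridge $F=F_i\cap F_j$. The mirrors of $W$ cut $\HH^d$ into \emph{chambers}, which are the translates of $P$. Every discrete reflection group arises in this way, and $P$ is a polytope if $W$ is a lattice.
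\item Lattices in $\mathrm{Isom}(\HH^d)$ that are isomorphic as abstract groups are conjugate.
\end{compactenum}
By (F1), in a Coxeter polyhedron all the numbers $-g_{ij}$, $i\ne j$, lie in the set
\[
\mathcal V=\{\cos(\pi/m):m\ge2\}\cup[1,\infty).
\]
Note that every nonzero element of $\mathcal V$ is at least $1/2$.

A triangulation of a space form is \emph{geometric} if its simplices are convex geodesic simplices. We use two cases of the main results of~\cite{AB}.

\begin{theorem}[Adiprasito--Benedetti \cite{AB}]\label{thm:AB}
Let $X$ be the round sphere $S^k$ or the flat torus $\R^k/\Z^k$. There is a constant $c$, depending only on $k$, such that $X$ has at most $c^N$ combinatorial types of geometric triangulations with at most $N$ facets.
\end{theorem}

The proof builds on the count of locally constructible triangulations by Benedetti and Ziegler~\cite{BZ}. Their result already covers the spheres that bound convex polytopes, but not the torus.

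\section{Acute-angled polyhedra}

A simple $d$-polytope with $n$ facets can have on the order of $n^{\lfloor d/2\rfloor}$ flags. For such a polytope, Theorem~\ref{thm:AB} says nothing useful. Our first task is to show that this cannot happen in the absence of obtuse angles. In this section, $P$ is an acute-angled polytope or a periodic Coxeter polyhedron. We fix
\[
K=5^d .
\]

\begin{lemma}\label{lem:packing}
For every $x\in\HH^d$, at most $K$ indices $j$ satisfy $|\ip x{e_j}|\le2$.
\end{lemma}

\begin{proof}
Choose coordinates with $x=(1,0,\dots,0)$, and write $e_j=(t_j,v_j)$ with $v_j\in\R^d$. For the indices in question we have $|v_j|^2=1+t_j^2\le5$. For $j\neq k$, fact (F1) gives
\[
|v_j-v_k|^2\ \ge\ \ip{e_j-e_k}{e_j-e_k}\ =\ 2-2g_{jk}\ \ge\ 2 .
\]
So the open balls of radius $\sqrt2/2$ around the points $v_j$ are disjoint, and they lie in a ball of radius $\sqrt5+\sqrt2/2$. There are at most $(1+\sqrt{10})^d\le K$ of them.
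\end{proof}

The next proof is a hyperbolic form of a familiar argument for systems of balls of bounded overlap: a ball meets only boundedly many larger ones, cf.~\cite{MTTV}.

\begin{proposition}\label{prp:flags}
$\varphi(P)\le K^d\,n(P)$.
\end{proposition}

\begin{proof}
If $P$ is a polytope, let $o$ be an interior point. If $P$ is periodic, let $o$ be a null vector representing $\infty$, with $o_0>0$. In both cases $o$ is fixed by $L$, we have $\ip oo\le0$, and $\sigma_i:=-\ip o{e_i}$ is positive for all $i$. Define
\[
N_i=\{j:\ g_{ij}\ge-1\ \text{ and }\ \sigma_j\le\sigma_i\}.
\]
We claim that $|N_i|\le K$. The vector $y=o+\sigma_ie_i$ satisfies $\ip yy=\ip oo-\sigma_i^2\le-\sigma_i^2$ and $\ip y{e_i}=0$. For $j\in N_i$ with $j\ne i$ we have
\[
|\ip y{e_j}|=\sigma_j+\sigma_i|g_{ij}|\le2\sigma_i .
\]
Rescaling $y$ to a point of $\HH^d$ and applying Lemma~\ref{lem:packing} proves the claim.

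Now consider a flag, and let $v$ be its vertex. Among the facets containing $v$, choose $F_i$ with $\sigma_i$ maximal. Two hyperplanes with a common point, ordinary or ideal, have $g_{ij}\ge-1$. So every facet containing $v$ has its index in $N_i$. The flag is determined by $d$ such facets: its top face, and for each lower face a facet that cuts it out of the face above. Hence at most $K^d$ flags lead to any given $i$. Passing to $L$-orbits finishes the proof.
\end{proof}

\begin{theorem}\label{thm:types}
For fixed $d$, the number of combinatorial types of acute-angled polytopes in $\HH^d$ with at most $n$ facets is at most exponential in $n$.
\end{theorem}

\begin{proof}
View the polytope in the Klein model. Subdivide its boundary barycentrically, and project it radially from an interior point. This yields a geometric triangulation of $S^{d-1}$ with one facet for each flag. By Proposition~\ref{prp:flags}, it has at most $N=K^dn$ facets, and so at most $dN$ vertices. Mark each vertex with the dimension of the face it stands for. The marked triangulation determines the face lattice. By Theorem~\ref{thm:AB}, there are at most $c^Nd^{\,dN}$ marked triangulations.
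\end{proof}

\section{Coxeter polytopes of bounded volume}

We now relate the combinatorics to the volume. In this section, $P$ is a Coxeter polyhedron, either a polytope or periodic.

We first show that each facet contains a point that is far from all other facets. This is an elementary statement in the spirit of the Kazhdan--Margulis theorem~\cite{KM}. For linear bounds in the volume that hold for general lattices, see Gelander~\cite{Gelander} and Samet~\cite{Samet}. The proof uses a spectral gap for Coxeter diagrams. Much finer results of this kind are known~\cite{McMullen}, but we only need the following.

For a symmetric nonnegative matrix $A$, we write $\rho(A)$ for its largest eigenvalue. The \emph{graph} of $A$ joins two indices when the corresponding entry is nonzero.

\begin{lemma}\label{lem:gap}
There is an $\eta>0$, depending only on $d$, with the following property. Let $A$ be a symmetric matrix of order at least $3$ and at most $K$, with zero diagonal, entries in $\mathcal V$, and connected graph. If $\rho(A)>1$, then $\rho(A)\ge1+\eta$.
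\end{lemma}

\begin{proof}
Only finitely many such matrices have all entries smaller than $\cos(\pi/7)$. So suppose that some entry $A_{jk}$ is at least $\cos(\pi/7)$. The graph is connected and has a third vertex, so $j$ or $k$ has another neighbor, joined to it by an entry of at least $1/2$. By monotonicity of $\rho$ on nonnegative matrices,
\[
\rho(A)^2\ \ge\ \cos^2(\pi/7)+\tfrac14\ >\ 1.06 . \qedhere
\]
\end{proof}

\begin{proposition}\label{prp:thick}
There is a $\delta_0>0$, depending only on $d$, such that every facet $F_i$ contains a point $x$ with $s_j(x)\ge\delta_0$ for all $j\ne i$.
\end{proposition}

\begin{proof}
The function $\min_{j\ne i}s_j$ is continuous on $F_i$ and positive on its relative interior. It tends to zero at each ideal vertex of $F_i$. So it attains a maximum $\delta>0$ at some point $x$ of the relative interior. We may assume $\delta\le1$. Put
\[
J=\{j\ne i:\ s_j(x)=\delta\},\qquad I=J\cup\{i\}.
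\]
By Lemma~\ref{lem:packing}, $|I|\le K$.

\smallskip\noindent\emph{The first-order condition.}
No vector tangent to $H_i$ at $x$ strictly increases all the $s_j$ with $j\in J$. By Gordan's theorem, some nontrivial nonnegative combination of the $e_j$, $j\in J$, is orthogonal to the tangent space. It therefore lies in the span of $x$ and $e_i$, and we can write
\[
\sum_{k\in I}\lambda_ke_k=\kappa x,\qquad\text{where }\ \lambda_j\ge0\ \text{ for } j\in J,\quad \ell:=\sum_{j\in J}\lambda_j>0 .
\]
Pairing with $e_i$ gives $\lambda_i=\sum_{j\in J}\lambda_j|g_{ij}|\ge0$. Pairing with $x$ gives $\kappa=\delta\ell$. Let $G=(g_{kl})_{k,l\in I}$ and $A=\mathrm{Id}-G$. Pairing with each $e_k$, we obtain
\begin{equation}\label{eq:balance}
(A\lambda)_j=\lambda_j+\delta^2\ell\quad(j\in J),\qquad\qquad (A\lambda)_i=\lambda_i .
\end{equation}

\smallskip\noindent\emph{The set $J$ has at least three elements.}
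Suppose the vectors $e_k$, $k\in I$, do not span $\R^{d,1}$. Then some nonzero $z$ is orthogonal to all of them, and hence to $x$. So $z$ is spacelike, and we may assume $\ip zz=1$. The points $x_t=(x+tz)/\sqrt{1-t^2}$ lie on $H_i$ and satisfy $s_j(x_t)=\delta/\sqrt{1-t^2}$ for $j\in J$. For small $t>0$ this contradicts the maximality of $\delta$. Thus $|J|\ge d\ge3$.

\smallskip\noindent\emph{The set $J$ lies in one component.}
Let $I'$ be a connected component of the graph of $A$ that meets $J$. By \eqref{eq:balance}, $\lambda$ does not vanish identically on $I'$. By the formula for $\lambda_i$, it then does not vanish identically on $I'\cap J$. So the vector $y=\sum_{k\in I'}\lambda_ke_k$ satisfies
\[
\ip yy=\sum_{k\in I'}\lambda_k(G\lambda)_k=-\delta^2\ell\sum_{j\in I'\cap J}\lambda_j<0 .
\]
Two such components would give two orthogonal timelike vectors, which is impossible. Hence $J\subseteq I'$. Let $A'$ be the restriction of $A$ to $I'$. Since $\ip yy<0$, we have $\rho(A')>1$. By Lemma~\ref{lem:gap}, $\rho(A')\ge1+\eta$.

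\smallskip\noindent\emph{Conclusion.}
Let $\mu=\max_{k\in I'}\lambda_k$, so that $\ell\le K\mu$. If $k,l\in I'$ are adjacent, then \eqref{eq:balance} gives
\[
\tfrac12\lambda_l\ \le\ (A\lambda)_k\ \le\ \lambda_k+\delta^2K\mu .
\]
Following a path from an index where $\mu$ is attained, we get $\lambda_k\ge2^{-K}\mu-2\delta^2K\mu$ for all $k\in I'$. If $\delta^2>2^{-K-2}/K$, we are done. Otherwise $\lambda_k\ge2^{-K-1}\mu$ for all $k\in I'$, and \eqref{eq:balance} yields
\[
(A\lambda)_k\le(1+2^{K+1}K\delta^2)\,\lambda_k\qquad(k\in I').
\]
As $\lambda$ is positive on $I'$, this implies $\rho(A')\le1+2^{K+1}K\delta^2$. Therefore $\delta^2\ge2^{-K-1}\eta/K$.
\end{proof}

\begin{cor}\label{cor:comparable}
$n(P)\lesssim\vol(P)\lesssim\varphi(P)\lesssim n(P)$.
\end{cor}

\begin{proof}
Let $\sinh\varepsilon=\delta_0$. Choose points $x_i\in F_i$ as in Proposition~\ref{prp:thick}, equivariantly under $L$. They are at distance at least $\varepsilon$ from each other. One half of the open ball of radius $\varepsilon/2$ around $x_i$ lies in $P$, and these half-balls are disjoint. This gives the first inequality.

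For the second, subdivide the facets barycentrically and cone from an interior point, or from $\infty$ if $P$ is periodic. This covers $P/L$ by $\varphi(P)$ simplices, and the volume of a simplex in $\HH^d$ is bounded in terms of $d$. The third inequality is Proposition~\ref{prp:flags}.
\end{proof}

It remains to control the angles. We place a collar around each ridge with a small angle. This is the only step that needs $d\ge4$.

\begin{proposition}\label{prp:angles}
If $d\ge4$, then $\sum_F m_F^{\,d-2}\lesssim\vol(P)$, where $F$ runs over the $L$-orbits of ridges.
\end{proposition}

\begin{proof}
The ridges with $m_F\le6$ contribute $\lesssim\varphi(P)\lesssim\vol(P)$. So let $F=F_i\cap F_j$ be a ridge with $m=m_F\ge7$. Let $E$ be the euclidean plane spanned by $e_i$ and $e_j$, and let $U=H_i\cap H_j$. Define $r>0$ by
\[
\cosh r=\frac1{2\sin(\pi/m)} .
\]
The right-hand side is at least $1.15$, and at least $m/2\pi$. Every point of $\HH^d$ has the form
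\begin{equation}\label{eq:polar}
x=u\cosh t+w\sinh t,\qquad u\in U,\quad w\in E,\quad \ip ww=1,\quad t\ge0 .
\end{equation}

Let $k\ne i,j$, and suppose that $e_k$ is not orthogonal to $E$. Write $e_k=p+q$ with $p\in E$ and $q\perp E$. The numbers $a=-g_{ik}$ and $b=-g_{jk}$ are nonnegative, and one of them is at least $1/2$. Hence
\[
|p|^2=\frac{a^2+b^2+2ab\cos(\pi/m)}{\sin^2(\pi/m)}\ \ge\ \cosh^2r .
\]
So $\ip qq=1-|p|^2<0$, and $|\ip uq|\ge\sqrt{|p|^2-1}$ for all $u\in U$. Since $U$ is connected and contains $F$, the sign of $\ip uq$ is negative throughout. For $x$ as in \eqref{eq:polar} with $t\le r$, we have $\cosh t\le|p|$, and therefore
\begin{equation}\label{eq:far}
\ip x{e_k}\ \le\ -\sqrt{|p|^2-1}\,\cosh t+|p|\sinh t\ \le\ 0 .
\end{equation}

In particular, $F$ is cut out of $U$ by those $e_k$ that are orthogonal to $E$. These are unit normals within $U$, and their inner products lie in $-\mathcal V$. So $F$ is itself a Coxeter polytope, of dimension $d-2$. Its $(d-2)$-dimensional volume is thus $\gtrsim1$. For $d\ge5$ this follows from Corollary~\ref{cor:comparable}. For $d=4$, it is the classical bound $\pi/42$ for the area of a Coxeter polygon.

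Let $T_F$ be the set of points \eqref{eq:polar} with $u\in F$, $t\le r$, $\ip w{e_i}\le0$ and $\ip w{e_j}\le0$. Such a point satisfies the inequalities indexed by $i$ and $j$ by definition. It satisfies those with $e_k\perp E$ because $u\in F$, and all the others by \eqref{eq:far}. Thus $T_F\subseteq P$. The vector $w$ ranges over an arc of length $\pi/m$, so the volume of $T_F$ equals
\[
\frac\pi m\,\vol_{d-2}(F)\int_0^r\cosh^{d-2}t\,\sinh t\,dt
\ =\ \frac\pi m\,\vol_{d-2}(F)\,\frac{\cosh^{d-1}r-1}{d-1}\ \gtrsim\ m^{d-2}.
\]
Finally, for $x\in T_F$ both $s_i(x)$ and $s_j(x)$ are at most $\sinh r\,\sin(\pi/m)\le1/2$. By Lemma~\ref{lem:packing}, no point of $P$ lies in more than $K^2$ of the sets $T_F$. Integrating over $P/L$ completes the proof.
\end{proof}

We can now prove Theorem~\ref{main:volume}.

\begin{theorem}\label{thm:volume}
For every $d\ge4$ there is a constant $C$ such that the number of isometry classes of Coxeter polytopes in $\HH^d$ of volume at most $V$ is at most $C^V$.
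\end{theorem}

\begin{proof}
We proceed in three steps:
\begin{compactenum}[\bf (I)]
\item we count the combinatorial types;
\item we count the ways to assign angles to a given type;
\item we check that the type and the angles determine the polytope.
\end{compactenum}
By Corollary~\ref{cor:comparable} there is nothing to count unless $V\gtrsim1$. So constant factors can be absorbed into $C$.

\smallskip\noindent\textbf{Part (I).}
By Corollary~\ref{cor:comparable}, a Coxeter polytope of volume at most $V$ has $\lesssim V$ facets. By Theorem~\ref{thm:types}, there are at most $C_1^V$ combinatorial types, with $C_1$ depending only on $d$.

\smallskip\noindent\textbf{Part (II).}
Fix a type, and let $R$ be its number of ridges. By Proposition~\ref{prp:angles}, the positive integers $m_F$ have sum at most $M$, for an integer $M\le C_2V$. The number of $R$-tuples of positive integers with sum at most $M$ is $\binom MR\le2^M$.

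\smallskip\noindent\textbf{Part (III).}
Suppose that $P$ and $P'$ have isomorphic face lattices, with equal angles at corresponding ridges. By (F2), their reflection groups $W$ and $W'$ have the same presentation. By (F3), some isometry conjugates $W$ to $W'$. It carries the mirrors of $W$ to those of $W'$, so it carries $P$ to a chamber of $W'$. That chamber is congruent to $P'$.

\smallskip
Altogether there are at most $(2^{C_2}C_1)^V$ isometry classes.
\end{proof}

\begin{cor}\label{cor:facets}
There are absolute constants $1<c_1<c_2$ such that, for all large $n$, the number of isometry classes of hyperbolic Coxeter polytopes of dimension at least four with at most $n$ facets lies between $c_1^n$ and $c_2^n$. Moreover, each such polytope of dimension $d$ has $m_F\lesssim n^{1/(d-2)}$ at every ridge $F$.
\end{cor}

\begin{proof}
In each dimension, Corollary~\ref{cor:comparable} gives $\vol(P)\lesssim n$. The upper bound then follows from Theorem~\ref{thm:volume}, because only the dimensions $d\le995$ occur~\cite{Khovanskii,Prokhorov}. For the lower bound take $d=4$. By Allcock's theorem~\cite{Allcock}, there are exponentially many Coxeter polytopes of volume at most $V$. By Corollary~\ref{cor:comparable}, each has $\lesssim V$ facets. The last statement follows from Proposition~\ref{prp:angles}.
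\end{proof}

\section{Quasi-reflective lattices}

Let $\Gamma$ be a lattice in $\mathrm{Isom}(\HH^d)$, and let $W$ be the subgroup generated by all reflections in $\Gamma$. Let $P$ be a chamber of $W$, and let $\Lambda$ be its stabilizer in $\Gamma$. Then $\Gamma=W\rtimes\Lambda$. We call $\Gamma$ \emph{quasi-reflective} if $\Lambda$ preserves the horospheres centered at some ideal point and acts cocompactly on them.

Place this point at $\infty$. By Bieberbach's theorem, the translations in $\Lambda$ form a normal subgroup $L_0$ of rank $d-1$. The quotient $\Lambda/L_0$ embeds into $\mathrm{GL}_{d-1}(\Z)$ as a finite subgroup, so its order is $\lesssim1$.

\begin{lemma}\label{lem:periodic}
The chamber $P$ is periodic with respect to $L_0$. Moreover, there is an integer $k$, depending only on $d$, and a linear automorphism of $\R^{d-1}$ that maps $kL_0$ onto $\Z^{d-1}$ and maps each projected facet of $P$ to a set of diameter less than $1/8$.
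\end{lemma}

\begin{proof}
Being $L_0$-invariant, $P$ lies in no vertical half-space and in no half-ball. So it is the region above a family of hemispheres. The lattice $\Gamma$ is finitely generated, so $W$ is generated by finitely many $\Lambda$-orbits of the reflections $r_i$. No proper subset of the $r_i$ generates $W$. Hence there are finitely many $L_0$-orbits of facets. The union of the closed base discs is then closed. If it missed a point, it would miss an open set, and $P/L_0$ would have infinite volume. This proves the first claim.

Let $\ell_0$ be the length of a shortest nonzero vector of $L_0$. Consider a facet on a hemisphere of radius $R$, and its translate by such a vector. For these two facets $g_{ij}=1-\ell_0^2/2R^2$, so (F1) gives $\ell_0^2\ge2R^2$. Thus every projected facet has diameter at most $\sqrt2\,\ell_0$.

Now take a reduced basis of $L_0$ in the sense of~\cite{LLL}. Its Gram--Schmidt vectors have length $\gtrsim\ell_0$, and its Gram--Schmidt coefficients are at most $1/2$ in absolute value. So the linear map $f$ that sends it to the standard basis has norm $\lesssim1/\ell_0$. The images of the projected facets under $f$ have diameter $\lesssim1$. For $k$ large enough in terms of $d$, the map $f/k$ is as required.
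\end{proof}

\begin{theorem}\label{thm:quasi}
For every $d\ge4$ there is a constant $C$ such that $\mathrm{Isom}(\HH^d)$ has at most $C^V$ conjugacy classes of quasi-reflective lattices of covolume at most $V$.
\end{theorem}

\begin{proof}
Let $\Gamma=W\rtimes\Lambda$ be such a lattice. Put $L=kL_0$, with $k$ as in Lemma~\ref{lem:periodic}. Then $L$ is normal in $\Lambda$, and its index is at most some $h$ depending only on $d$. Regard $P$ as periodic with respect to $L$. Then $\vol(P)\le hV$. By Corollary~\ref{cor:comparable} and Proposition~\ref{prp:angles}, we have $V\gtrsim1$ and
\[
\varphi(P)\lesssim V,\qquad \sum_Fm_F\lesssim V .
\]

We first count the pairs $(P,L)$. Apply the linear map of Lemma~\ref{lem:periodic} to the power diagram of $P$, and subdivide barycentrically. All cells have diameter less than $1/8$. So the subdivision descends to a simplicial complex on $\R^{d-1}/\Z^{d-1}$ whose simplices are convex. This is a geometric triangulation of the standard flat torus, with $\varphi(P)$ facets. Mark each vertex with the dimension of the face it stands for, and each vertex that stands for a ridge $F$ with $m_F$. By Theorem~\ref{thm:AB} and the count in Part (II) above, the number of marked triangulations that arise is at most exponential in $V$.

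The marked triangulation determines its universal cover, together with the action of the deck group. By (F2), it therefore determines the abstract group $W\rtimes L$. This group is a lattice, so (F3) determines it up to conjugacy. From it we recover $W$ as the subgroup generated by reflections, $P$ as a chamber of $W$, and $L$ as the stabilizer of $P$. Hence the number of pairs $(P,L)$, up to isometry, is at most exponential in $V$.

It remains to count the groups $\Lambda$ for a given pair. A symmetry of $P$ that fixes one flag fixes all flags, because the flags of the tiling are connected by adjacency. It then fixes all the $e_i$, and these span $\R^{d,1}$, so it is the identity. Thus $\Lambda$ is determined by the orbit of a single flag. This orbit is a union of at most $h$ orbits of $L$. That leaves at most $(\varphi(P)+1)^h$ choices, which is polynomial in $V$.
\end{proof}

If the stabilizer $\Lambda$ is finite, $\Gamma$ is called \emph{reflective}. Theorem~\ref{thm:volume} and the last paragraph give an exponential bound for reflective lattices when the order of $\Lambda$ is bounded. We leave open whether this restriction can be removed.

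\end{document}
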